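\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\newcommand{\term}[1]{\emph{\textbf{#1}}}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title{Uniqueness of the infinite cluster for all Gibbs states\\ of the Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
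  Let $\mu$ be a Gibbs measure of the nearest-neighbor Ising ferromagnet on $\Z^d$ at a
  positive temperature. We prove that, $\mu$-almost surely, there is at most one infinite
  cluster of plus spins and at most one infinite cluster of minus spins. No invariance of
  $\mu$ is assumed. The result therefore covers the interface states in dimension
  $d\ge 3$, which have not been classified and to which the Burton--Keane theorem does
  not apply. We also show that, in every Gibbs state, two vertices are joined by a path
  of plus spins with probability at least the average of their magnetizations.
\end{abstract}

{\footnotesize Keywords: Ising model; Uniqueness; Non-translation-invariant Gibbs states;
Cluster swapping}

\section{Introduction}\label{sec:intro}

A spin system on $\Z^d$ is a probability measure on $\Omega=\{-1,+1\}^{\Z^d}$, equipped
with the product $\sigma$-algebra. Every configuration $\sigma\in\Omega$ can be read as a
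site percolation configuration. A \term{plus path} is a nearest-neighbor path all of whose
vertices have spin $+1$, and we write $x\con y$ if $x$ and $y$ are joined by such a path.
The connected components of $\{x:\sigma_x=+1\}$ are the \term{plus clusters}. Minus
clusters are defined in the same way.

The system studied here is the ferromagnetic Ising model without external field. Given
$\beta\in[0,\infty)$, a probability measure $\mu$ on $\Omega$ is a \term{Gibbs measure}
if, for each finite $\Lambda\subset\Z^d$, the conditional law of the spins in $\Lambda$
given the other spins is proportional to $\exp(\beta\sum\sigma_u\sigma_v)$. The sum is
over the edges $uv$ with at least one endpoint in $\Lambda$. Let $\mu^+$ and $\mu^-$ be
the Gibbs measures obtained from plus and minus boundary conditions, and set
$m^*=\mu^+(\sigma_0)$ and $\beta_c=\inf\{\beta:m^*>0\}$.

The study of infinite clusters in this model goes back to Coniglio, Nappi, Peruggi and
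Russo~\cite{cnpr}, who showed that plus spins percolate under $\mu^+$ when $m^*>0$. For
translation-invariant Gibbs measures, the infinite cluster of each sign is unique by the
work of Gandolfi~\cite{gandolfi} and of Burton and Keane~\cite{bk}. In the plane this
accounts for all Gibbs measures. Indeed, building on Russo's analysis of infinite
clusters~\cite{russo}, Aizenman~\cite{aizenman} and Higuchi~\cite{higuchi} proved that
they are all mixtures of $\mu^+$ and $\mu^-$.

The situation is different for $d\ge3$. Dobrushin~\cite{dobrushin} constructed Gibbs
measures at low temperature that contain an interface and are not translation invariant,
and the description of all such measures is a long-standing problem; see~\cite{ds}. We
address the question of how many infinite clusters an arbitrary Gibbs measure can have.
For instance, can two infinite regions of plus spins be kept apart by a region of minus
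spins? To our knowledge, the answer was not known in any dimension $d\ge3$, even at very
low temperature. Few uniqueness results are available without invariance. Benjamini and
Tassion~\cite{bt} obtained one for sprinkled everywhere percolating subgraphs of $\Z^d$,
whereas Benjamini and Kozma~\cite{bkozma} showed that subexponential growth and
invariance in one direction do not suffice, even for Bernoulli percolation.

Our main result answers the question in all dimensions and at all positive temperatures.

\begin{thm}[Uniqueness of the infinite cluster]\label{thm:uniqueness}
  Let $d\ge2$ and $\beta\in[0,\infty)$, and let $\mu$ be any Gibbs measure. Then,
  $\mu$-almost surely, there is at most one infinite plus cluster and at most one infinite
  minus cluster. If $\mu$ is extremal and $\mu\ne\mu^-$, there is almost surely exactly
  one infinite plus cluster.
\end{thm}

By symmetry, an extremal Gibbs measure other than $\mu^+$ and $\mu^-$ has exactly one
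infinite cluster of each sign.

Let us explain why the usual arguments do not give this. The method of~\cite{bk} shows
that trifurcations have density zero. Without invariance, this does not exclude their
presence, and it says nothing against exactly two infinite clusters. Energy considerations
alone cannot suffice either, since the statement is false at zero temperature. The
configuration $\sigma_x=\operatorname{sgn}\bigl((x_1-\frac12)(x_2-\frac12)\bigr)$ changes
sign at most once along each coordinate line, so no finite modification lowers its energy,
and it has two infinite clusters of each sign.

Although $\mu$ need not be translation invariant, the interaction is. We exploit this by
comparing a configuration with its own translate by a vector $z$. If $x$ and $x+z$ lie in
distinct plus clusters, finite energy prevents these clusters from running parallel to
each other forever. One can then reverse a finite piece of the first cluster, together
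with its translate in the second, without changing the weight of the configuration. The
simplest consequence of this operation is our second result.

\begin{thm}[Connection inequality]\label{thm:connection}
  Let $d\ge2$ and $\beta\in[0,\infty)$. For every Gibbs measure $\mu$ and all
  $x,y\in\Z^d$,
  \[
    \mu(x\con y)\ \ge\ \frac{\mu(\sigma_x)+\mu(\sigma_y)}{2}.
  \]
\end{thm}

Several ingredients have precedents. Exchanging two independent samples on their
disagreement clusters is due to van den Berg~\cite{vdb}. The version with auxiliary bonds
used below is that of Chayes, Machta and Redner~\cite{cmr}, and is an instance of
Sheffield's cluster swapping~\cite{sheffield}. Similar moves inside a single sample, based
on an involution of the lattice, appear in the algorithms of~\cite{dk,hb}, and comparison
with a translate is central to the planar theory~\cite{aizenman,gh}. What we add is the
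use of a translation inside one sample, together with the fact that the resulting move is
finite whenever it involves two distinct clusters.

The paper is organized as follows. In Section~\ref{sec:patches} we couple $\mu$ with
$\mu^-$ so that the two samples differ on an explicit set $D$. Section~\ref{sec:translate}
contains the comparison with a translate and the proof of Theorem~\ref{thm:connection}. In
Section~\ref{sec:density} we show that every Gibbs measure other than $\mu^-$ contains a
positive fraction of the plus phase. Theorem~\ref{thm:uniqueness} is proved in
Section~\ref{sec:uniqueness}, by showing that $D$ lies in a single plus cluster and that
every infinite plus cluster meets $D$.

\section{Comparison with the minus phase}\label{sec:patches}

\subsection{General background}\label{sec:background}

Let $\Lambda_n=\{-n,\dots,n\}^d$. For $\Lambda\subset\Z^d$, we denote by $\partial\Lambda$
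the set of vertices of $\Lambda$ with a neighbor outside $\Lambda$, by $\partial_e\Lambda$
the set of edges $uv$ with $u\in\Lambda$ and $v\notin\Lambda$, and by
$\mathsf E(\Lambda)$ the set of edges with both endpoints in $\Lambda$. We also write
\[
  (\tau_z\sigma)_u=\sigma_{u+z},\qquad
  M_r(\sigma)=\frac1{|\Lambda_r|}\sum_{u\in\Lambda_r}\sigma_u .
\]

Two properties follow at once from the definition of a Gibbs measure $\mu$. First, given
all the other spins, each spin takes either value with probability at least
$\kappa=(1+e^{4d\beta})^{-1}$. This is the \term{finite energy} property. Second, if $T_W$
reverses the spins in a finite set $W$, then for every measurable $g\ge0$,
\begin{equation}\label{eq:reversal}
  \mu(g)=\mu\Bigl(g(T_W\sigma)\exp\Bigl[-2\beta\sum_{uv\in\partial_eW}\sigma_u\sigma_v\Bigr]\Bigr).
\end{equation}

We shall use the following known results.
\begin{enumerate}[label=\textbf{(R\arabic*)}]
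\item\label{r:basic} Every Gibbs measure lies between $\mu^-$ and $\mu^+$ in the
  stochastic order and is a mixture of extremal Gibbs measures. Extremal measures are tail
  trivial. The measures $\mu^\pm$ are extremal, translation invariant and ergodic, and the
  Gibbs measure is unique if $m^*=0$; see~\cite{fv}. For $d\ge3$, one has $m^*=0$ at
  $\beta=\beta_c$~\cite{ads}.
\item\label{r:bk} Under $\mu^+$ and under $\mu^-$, there is almost surely at most one
  infinite cluster of each sign~\cite{bk}.
\item\label{r:phases} If $d\ge3$ and $\beta>\beta_c$, every translation-invariant Gibbs
  measure is a convex combination of $\mu^+$ and $\mu^-$~\cite{bodineau06}.
\item\label{r:decay} If $d\ge3$ and $\beta>\beta_c$, then
  $\mu^+(\sigma_x\sigma_y)-(m^*)^2$ decays exponentially in $\|x-y\|$~\cite{dgr}.
\end{enumerate}

For $r<R$, let $\mathsf U_{r,R}$ be the following local event: any two vertices of
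$\Lambda_r$ that are joined to $\partial\Lambda_R$ by plus paths are joined to each other
by a plus path inside $\Lambda_R$. A configuration with at most one infinite plus cluster
belongs to $\mathsf U_{r,R}$ for all large $R$. Hence~\ref{r:bk} gives
\begin{equation}\label{eq:local-uniqueness}
  \lim_{R\to\infty}\mu^\pm(\mathsf U_{r,R})=1\qquad\text{for every }r.
\end{equation}

\subsection{Patches}

Let $(\sigma,\rho)$ be a pair of configurations. A vertex $u$ is \term{positive} if
$\sigma_u=\rho_u=+1$ and \term{negative} if $\sigma_u=\rho_u=-1$. Given the pair, each
edge whose endpoints are both positive or both negative is declared \term{active} with
probability $1-e^{-4\beta}$, independently of the others. No other edge is active. Let
$\eta$ be the set of active edges. A \term{patch} is a connected component of the graph
formed by the positive and negative vertices and the active edges. Thus every patch is
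either positive or negative.

The next lemma is the swapping symmetry of~\cite{cmr,sheffield}, written for the pair
$(\sigma,-\rho)$.

\begin{lem}\label{lem:swap}
  Let $F$ be a finite connected set. Let $\sigma$ and $\rho$ be independent, with laws
  satisfying~\eqref{eq:reversal} for $W=F$. Consider the map that reverses both $\sigma$
  and $\rho$ on $F$ if $F$ is a patch, and does nothing otherwise. This map preserves the
  law of $(\sigma,\rho,\eta)$.
\end{lem}

\begin{proof}
  Let $n_+$ and $n_-$ be the numbers of edges of $\partial_eF$ whose endpoint outside $F$
  is positive and negative, respectively. Suppose that all vertices of $F$ are positive.
  The edges of $\partial_eF$ are then all inactive with conditional probability
  $e^{-4\beta n_+}$. After the reversal this probability is $e^{-4\beta n_-}$, and the
  conditional law of the remaining edges is unchanged. By~\eqref{eq:reversal}, the
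  reversal multiplies the weight of $(\sigma,\rho)$ by
  \[
    \exp\Bigl[-2\beta\sum_{uv\in\partial_eF}(\sigma_v+\rho_v)\Bigr]=e^{-4\beta(n_+-n_-)} .
  \]
  The two changes cancel. So a triple in which $F$ is a positive patch has the same weight
  as its image, in which $F$ is a negative patch.
\end{proof}

For a Gibbs measure $\mu$, let $\QQ$ be the law of $(\sigma,\rho,\eta)$ when
$\sigma\sim\mu$ and $\rho\sim\mu^+$ are independent. Let $D$ be the union of the infinite
patches, and define
\begin{equation}\label{eq:tilde}
  \widetilde\sigma_u=\begin{cases}-1,&\text{if }u\in D,\\ \sigma_u,&\text{if }u\notin D.\end{cases}
\end{equation}

\begin{prop}\label{prop:coupling}
  Let $d\ge3$ and $\beta>\beta_c$. Under $\QQ$, there is almost surely no infinite
  negative patch, and $\widetilde\sigma$ has law $\mu^-$.
\end{prop}

\begin{proof}
  Negative patches can only grow when $\sigma$ decreases. By~\ref{r:basic}, it is
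  therefore enough to prove the first assertion for $\mu=\mu^-$.

  Let $\mu_n^\pm$ be the Ising measures in $\Lambda_n$ with all spins outside $\Lambda_n$
  fixed to $\pm1$, and take $\sigma\sim\mu_n^-$ and $\rho\sim\mu_n^+$ independent. All
  patches are contained in $\Lambda_n$. Set $s=(\sigma+\rho)/2$, which equals $\pm1$ on
  patches and $0$ elsewhere. By Lemma~\ref{lem:swap}, reversing the patch of $x$ preserves
  the law. Hence the probability that $x$ and $y$ lie in the same patch is
  \[
    \EE[s_xs_y]=\tfrac12\bigl(\mu_n^+(\sigma_x\sigma_y)-\mu_n^+(\sigma_x)\mu_n^+(\sigma_y)\bigr).
  \]
  Lying in the same patch is an increasing union of local events. Letting $n\to\infty$, we
  find that its probability for $\sigma\sim\mu^-$ and $\rho\sim\mu^+$ is at most
  $\frac12(\mu^+(\sigma_x\sigma_y)-(m^*)^2)$. This is summable in $y$ by~\ref{r:decay}, so
  all patches are finite. The first assertion follows.

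  Return to a general $\mu$. By Lemma~\ref{lem:swap}, reversing all the patches contained
  in $\Lambda_n$ preserves $\QQ$. Letting $n\to\infty$, so does reversing all finite
  patches. Let $\rho'\sim\mu^+$ be the second configuration after this operation. On
  finite patches, $-\rho'=\rho=\sigma$. Outside all patches, $-\rho'=-\rho=\sigma$. On
  $D$, all of whose vertices are positive, $-\rho'=-1$. Thus $\widetilde\sigma=-\rho'$,
  which has law $\mu^-$.
\end{proof}

\section{Comparison with a translate}\label{sec:translate}

Throughout this section, $d\ge2$, $\beta\in[0,\infty)$, $\mu$ is any Gibbs measure, and
$x,z\in\Z^d$ are fixed with $z\ne0$.

\subsection{Parallel paths}

\begin{lem}\label{lem:parallel}
  The following holds $\mu$-almost surely. If there is an infinite self-avoiding path
  $\gamma$ starting from $x$ such that both $\gamma$ and $\gamma+z$ are plus paths, then
  $x\con x+z$.
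\end{lem}

\begin{proof}
  Let $V_k$ be the set of vertices within Euclidean distance $k$ of the line
  $x+\mathbb Rz$. Note that $V_k+z=V_k$. The cross-sections
  $\{u\in V_k: j\le\langle u,z\rangle/\|z\|_2<j+1\}$, $j\in\Z$, have bounded size. By
  finite energy, infinitely many of them in each direction contain no plus spin. So,
  almost surely, no $V_k$ contains an infinite self-avoiding plus path.

  Let $\mathcal A_k$ be the event that $x$ and $x+z$ are not joined by a plus path in
  $V_k$, and that for some $u\in\partial V_k$ there are plus paths in $V_k$ from $x$ to
  $u$ and from $x+z$ to $u+z$. If $\gamma$ is as in the statement and $x\ncon x+z$, then
  stopping $\gamma$ just before it first leaves $V_k$ shows that $\mathcal A_k$ occurs for
  every $k$. It therefore suffices to prove that $\mu(\mathcal A_k)\to0$.

  Condition on the spins in $V_k$, which determine $\mathcal A_k$. On this event, choose
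  $u$ as above and a neighbor $v\notin V_k$ of $u$. Let $\ell$ be the unit vector
  orthogonal to $z$ that points from the line to $v$. The half-space
  $\{w:\langle w-v,\ell\rangle\ge0\}$ is disjoint from $V_k$. Pick a signed coordinate
  vector $e$ with $\langle e,\ell\rangle\ge1/d$, and let $m=\|z\|_1$. Starting from $v$,
  take $dm$ steps in direction $e$, then follow a shortest path with total displacement
  $z$, and then take $dm$ steps in direction $-e$. This joins $v$ to $v+z$ inside the
  half-space and uses at most $(2d+1)m+1$ vertices. With conditional probability at least
  $c=\kappa^{(2d+1)m+1}$, all of them have spin $+1$, in which case $x\con x+z$. Hence
  \[
    c\,\mu(\mathcal A_k)\le\mu(x\con x+z,\text{ but not within }V_k).
  \]
  The right-hand side tends to $0$ as $k\to\infty$, and $c$ does not depend on $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:connection}}

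We now form the patches of the pair $(\sigma,\tau_z\sigma)$, where $\sigma\sim\mu$. Thus
$u$ is positive if $\sigma_u=\sigma_{u+z}=+1$ and negative if $\sigma_u=\sigma_{u+z}=-1$.
When $x$ is positive or negative, let $O$ be its patch. For a finite set $F$, write
\[
  \sigma^F=T_{F\cup(F+z)}\,\sigma .
\]
The two configurations are far from independent, so Lemma~\ref{lem:swap} does not apply.
The following part of it survives.

\begin{lem}\label{lem:key}
  Almost surely, $O$ is finite on the event $\{x\text{ positive},\ x\ncon x+z\}$.
  Moreover, for every measurable $f\ge0$,
  \[
    \EE\bigl[f(\sigma^O,O);\ x\text{ positive},\ x\ncon x+z\bigr]
    \le\EE\bigl[f(\sigma,O);\ x\text{ negative},\ |O|<\infty\bigr].
  \]
\end{lem}

\begin{proof}
  Call a finite connected set $F\ni x$ \term{admissible} if $F$ and $F+z$ are at graph
  distance at least $2$. Suppose that $x$ is positive and $x\ncon x+z$. By
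  Lemma~\ref{lem:parallel}, $O$ is almost surely finite. The sets $O$ and $O+z$ lie in two
  distinct plus clusters, so $O$ is admissible.

  Fix an admissible $F$ and let $W=F\cup(F+z)$. Then $\partial_eW$ is the disjoint union
  of $\partial_eF$ and its translate by $z$. Moreover, if $uv\in\partial_eF$ with
  $v\notin F$, then neither $v$ nor $v+z$ belongs to $W$. Consequently, the numbers
  \[
    n_\pm=\bigl|\{uv\in\partial_eF:\ \sigma_v=\sigma_{v+z}=\pm1\}\bigr|
  \]
  are not affected by $T_W$. Let $c(F)$ be the probability that Bernoulli bond percolation
  with parameter $1-e^{-4\beta}$ on $\mathsf E(F)$ connects $F$. By the definition of the
  active edges,
  \begin{align*}
    \PP(O=F,\ x\text{ positive}\mid\sigma)&=c(F)\,e^{-4\beta n_+}\one_{\{\sigma\equiv+1\text{ on }W\}},\\
    \PP(O=F,\ x\text{ negative}\mid\sigma)&=c(F)\,e^{-4\beta n_-}\one_{\{\sigma\equiv-1\text{ on }W\}}.
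  \end{align*}
  If $\sigma\equiv+1$ on $W$, then $\sum_{uv\in\partial_eW}\sigma_u\sigma_v=2(n_+-n_-)$.
  Applying~\eqref{eq:reversal} to
  $g(\sigma)=f(\sigma,F)\,c(F)\,e^{-4\beta n_-}\one_{\{\sigma\equiv-1\text{ on }W\}}$, we
  obtain
  \[
    \EE\bigl[f(\sigma,F);\ O=F,\ x\text{ negative}\bigr]
    =\EE\bigl[f(\sigma^F,F);\ O=F,\ x\text{ positive}\bigr].
  \]
  Summing over admissible $F$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:connection}]
  The case $x=y$ is trivial. Otherwise, Lemma~\ref{lem:key} with $z=y-x$ and $f\equiv1$
  gives $\mu(\sigma_x=\sigma_y=+1,\ x\ncon y)\le\mu(\sigma_x=\sigma_y=-1)$. Therefore
  \[
    \mu(x\con y)\ge\mu(\sigma_x=\sigma_y=+1)-\mu(\sigma_x=\sigma_y=-1)
    =\tfrac12\,\mu(\sigma_x+\sigma_y).\qedhere
  \]
\end{proof}

\section{Density of the plus phase}\label{sec:density}

In this section, $d\ge3$ and $\beta>\beta_c$. Given a Gibbs measure $\mu$, let
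$\overline\mu_n$ be the law of $\tau_z\sigma$, where $\sigma\sim\mu$ and $z$ is
independent and uniform on $\Lambda_n\setminus\{0\}$. Every limit point of
$(\overline\mu_n)$ is a translation-invariant Gibbs measure. By~\ref{r:phases}, it has the
form $a\mu^++(1-a)\mu^-$ with $a\in[0,1]$.

\begin{prop}\label{prop:density}
  If $\mu\ne\mu^-$, then $a>0$ for every limit point of $(\overline\mu_n)$.
\end{prop}

The proof is a probabilistic version of the density estimates for minimal surfaces and
phase boundaries; see for example~\cite{cc}. The block argument is in the spirit of Kesten
and Zhang~\cite{kz} and Pisztora~\cite{pisztora}.

\subsection{Technical lemmas}

Let $p=1-e^{-2\beta}$. For a finite set $\Lambda$ and a partition $\xi$ of
$\partial\Lambda$, the \term{random-cluster measure} $\phi_\Lambda^\xi$ gives
$\omega\subset\mathsf E(\Lambda)$ a weight proportional to
$p^{|\omega|}(1-p)^{|\mathsf E(\Lambda)\setminus\omega|}2^{k^\xi(\omega)}$. Here
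$k^\xi(\omega)$ is the number of components of $(\Lambda,\omega)$ after the vertices in
each class of $\xi$ have been identified. The superscripts $0$ and $1$ stand for free and
wired boundary conditions, and $\phi^0,\phi^1$ are the infinite-volume limits. We use the
FKG inequality, the domain Markov property and the comparison between boundary conditions,
for which we refer to~\cite{grimmett}. Given all the other edges, an edge is open with
probability between $p/2$ and $p$. We need two more results of Bodineau, both valid for
$d\ge3$ and $\beta>\beta_c$.

\begin{enumerate}[label=\textbf{(R\arabic*)},start=5]
\item\label{r:free} One has $\phi^0=\phi^1$~\cite{bodineau06}.
\item\label{r:slab} There are $\ell\in\mathbb N$ and $c>0$ such that, for every $N$ and
  every $u$ in the slab $\Sigma_N=\{-N,\dots,N\}^2\times\{-\ell,\dots,\ell\}^{d-2}$, the
  $\phi^0_{\Sigma_N}$-probability that $0$ and $u$ are joined by an open path is at least
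  $c$~\cite{bodineau05}; see also~\cite{severo}.
\end{enumerate}

Given $\sigma\sim\mu$, open each edge whose endpoints have the same spin with probability
$p$, independently. Call the resulting set of open edges $\omega$, and let $\PP$ be the
joint law of $(\sigma,\omega)$. This is the \term{Edwards--Sokal coupling}. The components
of $\omega$ are called \term{FK clusters}. Let $\mathcal I$ be the union of the infinite FK
clusters with spin $+1$. Recall from~\cite[Section~4.6]{grimmett} that for $\mu=\mu^-$ the
configuration $\omega$ has law $\phi^1$, the set $\mathcal I$ is almost surely empty, and a
given vertex lies in an infinite FK cluster with probability $m^*$.

\begin{lem}\label{lem:es}
  Let $\mu$ be a Gibbs measure.
  \begin{enumerate}[label=\textbf{\alph*.}]
  \item For every box $\Lambda$, every event $\mathcal A$ determined by
    $\omega\cap\mathsf E(\Lambda)$ and every $t\ge0$,
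    \[
      \PP\bigl(\mathcal A,\ |\mathcal I\cap\partial\Lambda|\le t\bigr)
      \le(1-p)^{-2dt}\max_\xi\phi_\Lambda^\xi(\mathcal A).
    \]
  \item If $\mu\ne\mu^-$, then $\PP(\mathcal I\ne\emptyset)>0$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Let $\omega^{\rm out}=\omega\setminus\mathsf E(\Lambda)$. Let $S^\pm$ be the set of
  vertices of $\partial\Lambda$ that have spin $\pm1$ and lie in an infinite component of
  $\omega^{\rm out}$. Note that $S^+\subset\mathcal I\cap\partial\Lambda$. Let $\xi$ be
  the partition of $\partial\Lambda$ whose classes are $S^+\cup S^-$ and the traces of the
  finite components of $\omega^{\rm out}$.

  Take a box $\Lambda'\supset\Lambda$, and condition on $\omega^{\rm out}$ and on the
  spins outside $\Lambda'$. These data determine $S^\pm$ and $\xi$. Since
  $e^{\beta\sigma_u\sigma_v}=e^\beta(1-p+p\one_{\{\sigma_u=\sigma_v\}})$, the remaining
  spins and edges have conditional weight proportional to
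  \[
    p^{|\omega\cap\mathsf E(\Lambda)|}(1-p)^{|\mathsf E(\Lambda)\setminus\omega|}\,
    \one_{\{\sigma\text{ is constant on each FK cluster}\}} .
  \]
  Suppose that $\Lambda'$ contains every finite component of $\omega^{\rm out}$ that meets
  $\Lambda$. Summing over the spins shows that $\omega\cap\mathsf E(\Lambda)$ has law
  $\phi_\Lambda^\xi$, conditioned on there being no $\omega$-open path from $S^+$ to
  $S^-$. This condition holds if all edges of $\mathsf E(\Lambda)$ incident to $S^+$ are
  closed, so its $\phi_\Lambda^\xi$-probability is at least $(1-p)^{2d|S^+|}$. Letting
  $\Lambda'\uparrow\Z^d$ proves part~\textbf{a}.

  Now suppose that $\mathcal I=\emptyset$ almost surely. Then $S^+=\emptyset$, and the law
  of $\omega\cap\mathsf E(\Lambda)$ is a mixture of the measures $\phi_\Lambda^\xi$. The
  law of $\omega$ thus lies between $\phi^0$ and $\phi^1$, and equals $\phi^1$
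  by~\ref{r:free}. The weights above also show that the spin of a finite FK cluster is
  symmetric. All infinite FK clusters have spin $-1$, so $\mu(\sigma_x)=-m^*$ for every
  $x$. As $\mu$ dominates $\mu^-$ and has the same one-site marginals, $\mu=\mu^-$.
\end{proof}

Let $L$ be an odd positive integer. For $w\in\Z^d$, consider the \term{block}
$B_w=Lw+\{0,\dots,L-1\}^d$ and its enlargement $B_w'=Lw+\{-L,\dots,2L-1\}^d$. We say that
$w$ is \term{bad} if some component of $\omega\cap\mathsf E(B'_w)$ meets both $B_w$ and
$\partial B'_w$, but misses $B_{w'}$ for some neighbor $w'$ of $w$.

\begin{lem}\label{lem:bad}
  The quantity $\delta(L)=\max_\xi\phi^\xi_{B'_0}(0\text{ is bad})$ tends to $0$ as
  $L\to\infty$.
\end{lem}

\begin{proof}
  Let $\ell$ and $c$ be as in~\ref{r:slab}, and let $h=2\ell+1$. For
  $0\le j\le\lfloor L/h\rfloor$, set $\Delta_j=\{-jh,\dots,L-1+jh\}^d$. For $j\ge1$, the
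  shell $\Delta_j\setminus\Delta_{j-1}$ meets every block adjacent to $B_0$. It is a union
  of $2d$ plates, each having one side of length $h$ and $d-1$ sides of odd length
  $2N+1=L+2jh$. Two vertices of a plate that differ in one coordinate lie in a common copy
  of $\Sigma_N$ inside the plate, and any two vertices of the shell are linked by at most
  $3d$ such moves. By the FKG inequality, under the free measure on the shell any two of
  its vertices are connected with probability at least $c^{6d}$.

  Fix $u\in B_0$ and a neighbor $w'$ of $0$. Let $\mathcal E_j$ be the event that the
  component of $u$ in $\omega\cap\mathsf E(\Delta_j)$ meets $\partial\Delta_j$ and misses
  $B_{w'}$. These events decrease with $j$. Condition on a configuration of
  $\mathsf E(\Delta_{j-1})$ in $\mathcal E_{j-1}$, and pick an edge from the component of
  $u$ to the shell. With conditional probability at least $pc^{6d}/2$, this edge is open
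  and is joined to $B_{w'}$ inside the shell, so that $\mathcal E_j$ fails. A union bound
  over $u$ and $w'$ gives
  \[
    \delta(L)\le 2dL^d\bigl(1-pc^{6d}/2\bigr)^{\lfloor L/h\rfloor}.\qedhere
  \]
\end{proof}

Let $C_d=2^{3^d}$ and fix $L$ such that $C_d\,\delta(L)^{3^{-d}}\le e^{-1}$. Define
\[
  A=\{w:B_w\cap\mathcal I\ne\emptyset\},\qquad v_n=|A\cap\Lambda_n|,\qquad
  s_n=|A\cap\partial\Lambda_n|,\qquad N_n=|\partial\Lambda_n|.
\]
Every component of $A$ is infinite, so $v_n\ge1$ implies $s_n\ge1$. Moreover, a vertex of
$A$ with a neighbor outside $A$ is bad.

\begin{lem}\label{lem:iso}
  There is $K<\infty$ such that, almost surely on $\{\mathcal I\ne\emptyset\}$, for all
  large $n$,
  \begin{equation}\label{eq:iso}
    v_n^{(d-1)/d}\le K s_n\log(eN_n/s_n).
  \end{equation}
\end{lem}

\begin{proof}
  For a component $F$ of $A\cap\Lambda_n$, let $\Gamma(F)$ be the set of vertices of $F$
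  adjacent to the infinite component of $\Z^d\setminus F$. This set is $*$-connected, that
  is, connected for steps of $\ell^\infty$-length one~\cite[Lemma~2.1]{dp}. It contains
  the nonempty set $F\cap\partial\Lambda_n$, and its other vertices are bad. It has the
  same projections as $F$ on the coordinate hyperplanes, so
  $|\Gamma(F)|\ge|F|^{(d-1)/d}$ by the Loomis--Whitney inequality.

  Let $\Gamma$ be the union of the sets $\Gamma(F)$, and let $T=A\cap\partial\Lambda_n$.
  Then $|\Gamma|\ge v_n^{(d-1)/d}$, we have $\Gamma\cap\partial\Lambda_n=T$, every
  $*$-component of $\Gamma$ meets $T$, and all vertices of $\Gamma\setminus T$ are bad.

  There are at most $(eN_n/s)^s$ choices for $T$ with $|T|=s$. Given $T$, there are at
  most $C_d^k$ choices for $\Gamma$ with $|\Gamma|=k$, as one sees by exploring $\Gamma$
  from $T$ and recording the $*$-neighbors in $\Gamma$ of each explored vertex. The
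  enlarged blocks indexed by $\Gamma\setminus T$ lie in the box
  $\Lambda=\bigcup_{w\in\Lambda_n}B_w$, and at least $3^{-d}(k-s)$ of them are pairwise
  disjoint. By the domain Markov property, the vertices of $\Gamma\setminus T$ are all bad
  with $\phi^\xi_\Lambda$-probability at most $\delta(L)^{3^{-d}(k-s)}$, for every $\xi$.
  Finally, $|\mathcal I\cap\partial\Lambda|\le L^ds_n$. Part~\textbf{a} of
  Lemma~\ref{lem:es} now yields, for $1\le s\le N_n$ and $k_0\ge0$,
  \begin{align*}
    \PP\bigl(s_n=s,\ v_n^{(d-1)/d}\ge k_0\bigr)
    &\le\Bigl(\frac{eN_n}{s}\Bigr)^{s}(1-p)^{-2dL^ds}\sum_{k\ge k_0}C_d^s\,e^{-(k-s)}\\
    &\le\exp\bigl[K_1s\log(eN_n/s)-k_0\bigr],
  \end{align*}
  where $K_1$ depends only on $d$, $\beta$ and $L$. Take $K=K_1+3$ and
  $k_0=Ks\log(eN_n/s)$. Since $s\log(eN_n/s)\ge\log N_n$, the bound is at most $N_n^{-3}$.
  It is summable over $s\le N_n$ and $n$, and the Borel--Cantelli lemma concludes the
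  proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:density}}

We first show that there is a constant $c_0>0$ such that
\begin{equation}\label{eq:positive-density}
  \liminf_{n\to\infty}\frac{|\mathcal I\cap\Lambda_n|}{|\Lambda_n|}\ge c_0
  \qquad\text{almost surely on }\{\mathcal I\ne\emptyset\}.
\end{equation}
Work on this event, with $n$ so large that $v_n\ge1$ and~\eqref{eq:iso} holds from $n$ on.
Set $r_n=v_n^{1/d}\le3n$ and $t_n=s_n/r_n^{d-1}$. Since $N_n\le2d(3n)^{d-1}$,
inequality~\eqref{eq:iso} gives
\[
  1\le Kt_n\log(1/t_n)+Ct_n\log(9n/r_n)
\]
for a constant $C$. The first term is at most $1/2$ if $t_n$ is small enough, and
$\log(9n/r_n)\ge1$. In all cases, therefore, $t_n\ge c_1/\log(9n/r_n)$ for a constant
$c_1>0$. As $s_n=r_n^d-r_{n-1}^d\le dr_n^{d-1}(r_n-r_{n-1})$, we get
\[
  r_n-r_{n-1}\ge\frac{c_1}{d\log(9n/r_n)} .
\]
Summing this over the indices $n+1,\dots,2n$ and writing $u_n=r_n/n\in(0,3]$, we obtain
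\[
  u_{2n}\ge g(u_n),\qquad\text{where } g(u)=\frac{c_1}{2d\log(18/u)} .
\]
The function $g$ is increasing, and there is $u_*>0$ such that $g(u)\ge2u$ for $u\le u_*$.
Hence $u_{2n}\ge2\min(u_n,u_*)$, so that $u_{2^k}\ge u_*$ for all large $k$. Since $r_n$
is nondecreasing, $\liminf u_n\ge u_*/2$. Each block indexed by $A$ contains a vertex of
$\mathcal I$, and~\eqref{eq:positive-density} follows.

Now let $\nu=a\mu^++(1-a)\mu^-$ be a limit point of $(\overline\mu_n)$. Consider the local
event that $\sigma_0=+1$ and that the FK cluster of $0$ meets $\partial\Lambda_R$.
By~\eqref{eq:positive-density} and Fatou's lemma, its probability in the Edwards--Sokal
coupling of $\nu$ is at least $c_0\PP(\mathcal I\ne\emptyset)$ for every $R$. This number
is positive by part~\textbf{b} of Lemma~\ref{lem:es}. In the coupling of $\mu^-$, the
probability of the same event tends to $0$ as $R\to\infty$. Hence $a>0$.\qed

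\section{Uniqueness for arbitrary Gibbs measures}\label{sec:uniqueness}

We begin with some reductions. By spin-flip symmetry and~\ref{r:basic}, it suffices to
treat plus clusters under an extremal measure $\mu$. For $\mu=\mu^\pm$, uniqueness
is~\ref{r:bk}. If $\mu^+\ne\mu^-$, then Theorem~\ref{thm:connection} gives
$\mu^+(0\con y)\ge m^*>0$ for all $y$, so an infinite plus cluster exists $\mu^+$-almost
surely by tail triviality. There are no other extremal measures if
$d=2$~\cite{aizenman,higuchi} or if $\beta\le\beta_c$. From now on we therefore assume
that
\[
  d\ge3,\qquad\beta>\beta_c,\qquad\mu\text{ is extremal},\qquad\mu\ne\mu^- .
\]

By Proposition~\ref{prop:density}, we may fix a subsequence along which
$\overline\mu_n\to\nu=a\mu^++(1-a)\mu^-$ with $a>0$. All limits in $n$ below are taken
along this subsequence. Let $\PP_n$ be the joint law of $\sigma\sim\mu$, of an independent
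vector $z$ uniform on $\Lambda_n\setminus\{0\}$, of $\rho=\tau_z\sigma$, and of the set
$\eta$ of active edges of the pair $(\sigma,\rho)$.

Since $\mu$ is tail trivial, the conditional expectation of any $g\in L^1(\mu)$ given the
spins outside $\Lambda_k$ converges to $\mu(g)$ in $L^1$ as $k\to\infty$. Hence, for every
local function $f$,
\begin{equation}\label{eq:mixing}
  \lim_n\EE_n\bigl[g(\sigma)f(\tau_z\sigma)\bigr]=\mu(g)\,\nu(f).
\end{equation}
In particular, the law of $(\sigma,\rho,\eta)$ under $\PP_n$ converges on local events to
\begin{equation}\label{eq:limit}
  \PP_\infty=a\,\QQ+(1-a)\,\QQ',
\end{equation}
where $\QQ$ is as in Section~\ref{sec:patches} and $\QQ'$ is defined in the same way with
$\rho\sim\mu^-$. The symbol $\con$ always refers to plus paths of $\sigma$.

\subsection{Proof of Theorem~\ref{thm:uniqueness}: clusters that meet $D$}

For $x\in\Lambda_R$, let $\mathcal H_R^+(x)$ be the event that $x$ is positive and its
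patch meets $\partial\Lambda_R$. Define $\mathcal H_R^-(x)$ likewise, with $x$ negative.
Both are local events. The next lemma says that a long positive patch forces a connection
between $x$ and $x+z$ when $z$ lies in the plus phase.

\begin{lem}\label{lem:anchor}
  For every $x\in\Z^d$,
  \[
    \lim_{R\to\infty}\limsup_n\ \PP_n\bigl(\mathcal H^+_R(x),\ M_R(\rho)>0,\ x\ncon x+z\bigr)=0 .
  \]
\end{lem}

\begin{proof}
  Fix $\varepsilon\in(0,m^*/2)$. By tail triviality, $\limsup_rM_r(\sigma)$ is
  $\mu$-almost surely equal to a constant $b$. By the ergodic theorem, $M_r\to\pm m^*$
  almost surely under $\mu^\pm$. Choose first $r_1$ and then $r_2\ge r_1$ so large that
  $x\in\Lambda_{r_1}$ and that the local events
  \[
    \mathsf S=\Bigl\{\bigl|\max_{r_1\le r\le r_2}M_r-b\bigr|\le\varepsilon\Bigr\},\qquad
    \mathsf T^\pm=\Bigl\{\max_{r_1\le r\le r_2}|M_r\mp m^*|\le\varepsilon\Bigr\}
  \]
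  satisfy $\mu(\mathsf S)\ge1-\varepsilon$ and $\mu^\pm(\mathsf T^\pm)\ge1-\varepsilon$.
  For $R>r_2$, let
  \[
    \mathcal B_R=\mathcal H_R^+(x)\cap\bigl\{x\ncon x+z,\ \ \sigma\in\mathsf S,\ \
    \rho\in\mathsf T^+\cap\mathsf U_{r_2,R},\ \ \|z\|_\infty>2R\bigr\}.
  \]
  We have $\nu(\{M_R>0\}\setminus\mathsf T^+)\le\varepsilon+\mu^-(M_R>0)$. Together
  with~\eqref{eq:local-uniqueness}, this shows that the upper limit, as $R\to\infty$, of
  the quantity in the statement is at most
  \begin{equation}\label{eq:reduction}
    2\varepsilon+\limsup_{R\to\infty}\limsup_n\PP_n(\mathcal B_R).
  \end{equation}

  Suppose that $\mathcal B_R$ occurs. The patch $O$ of $x$ is almost surely finite by
  Lemma~\ref{lem:key}. The configuration $\sigma^O$ is obtained from $\sigma$ by changing
  the spins of $O\cup(O+z)$ from $+1$ to $-1$. Likewise, $\tau_z\sigma^O$ is obtained from
  $\rho$ by changing the spins of $O\cup(O-z)$ from $+1$ to $-1$.

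  We claim that $O-z$ does not meet $\Lambda_{r_2}$. Suppose instead that
  $u\in\Lambda_{r_2}$ and $u+z\in O$, so that $u+z\con x$. Then $\rho$ has a plus path
  from $u$ to $x-z\notin\Lambda_R$. By $\mathcal H_R^+(x)$, it also has a plus path from
  $x$ to $\partial\Lambda_R$. Since $\rho\in\mathsf U_{r_2,R}$, the vertices $u$ and $x$
  are joined by a plus path of $\rho$, that is, $u+z\con x+z$. This contradicts
  $x\ncon x+z$ and proves the claim.

  Thus every vertex of $\Lambda_{r_2}$ at which $\rho$ is changed is also a vertex at
  which $\sigma$ is changed. For $r\le r_2$, it follows that
  \[
    M_r(\sigma)-M_r(\sigma^O)\ \ge\ M_r(\rho)-M_r(\tau_z\sigma^O).
  \]
  If $\tau_z\sigma^O\in\mathsf T^-$, the right-hand side is at least $2m^*-2\varepsilon$
  for all $r\in[r_1,r_2]$. In that case
  \[
    \max_{r_1\le r\le r_2}M_r(\sigma^O)\le b+3\varepsilon-2m^*<b-\varepsilon ,
  \]
  so $\sigma^O\notin\mathsf S$. We have shown that, on $\mathcal B_R$, the set $O$ meets
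  $\partial\Lambda_R$ and either $\sigma^O\notin\mathsf S$ or
  $\tau_z\sigma^O\notin\mathsf T^-$. Applying Lemma~\ref{lem:key} conditionally on $z$,
  with $f$ the indicator of this property, we get
  \[
    \PP_n(\mathcal B_R)\le\mu(\mathsf S^c)+\PP_n\bigl(\mathcal H_R^-(x),\ \rho\notin\mathsf T^-\bigr).
  \]
  By~\eqref{eq:limit}, it follows that
  $\limsup_n\PP_n(\mathcal B_R)\le2\varepsilon+\QQ(\mathcal H_R^-(x))$. The last term
  tends to $0$ as $R\to\infty$ by Proposition~\ref{prop:coupling}.
  Hence~\eqref{eq:reduction} is at most $4\varepsilon$, and $\varepsilon$ was arbitrary.
\end{proof}

\begin{prop}\label{prop:one-cluster}
  $\QQ$-almost surely, at most one plus cluster of $\sigma$ meets $D$.
\end{prop}

\begin{proof}
  Fix $x,y\in\Z^d$. For large $R$, let $\mathcal G_R$ be the local event on which
  \begin{itemize}
  \item $\mathcal H_R^+(x)$ and $\mathcal H_R^+(y)$ occur, and $M_R(\rho)>0$;
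  \item $x$ and $y$ are joined by a plus path of $\rho$ inside $\Lambda_R$;
  \item $x$ and $y$ are not joined by a plus path of $\sigma$ inside $\Lambda_R$.
  \end{itemize}
  Under $\PP_n$, the second condition gives $x+z\con y+z$. So on $\mathcal G_R$ one of
  three things happens: $x\ncon x+z$, or $y\ncon y+z$, or $x\con y$ but not inside
  $\Lambda_R$. The first two cases are controlled by Lemma~\ref{lem:anchor}. The
  probability of the third does not depend on $n$ and tends to $0$ as $R\to\infty$.
  Therefore
  \[
    a\,\QQ(\mathcal G_R)\le\PP_\infty(\mathcal G_R)=\lim_n\PP_n(\mathcal G_R)
    \xrightarrow[R\to\infty]{}0 .
  \]
  Under $\QQ$, we have $M_R(\rho)\to m^*>0$ almost surely. Moreover, all vertices of $D$
  lie in the unique infinite plus cluster of $\rho$. Hence, almost surely on
  $\{x,y\in D,\ x\ncon y\}$, the event $\mathcal G_R$ occurs for all large $R$. Since
  $a>0$, Fatou's lemma gives $\QQ(x,y\in D,\ x\ncon y)=0$.
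\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniqueness}: clusters that avoid $D$}

Under $\QQ$, let $\mathcal A$ be the event that $\sigma$ has an infinite plus cluster
disjoint from $D$. In view of Proposition~\ref{prop:one-cluster}, uniqueness will follow
from $\QQ(\mathcal A)=0$. Recall from Proposition~\ref{prop:coupling} that the
configuration $\widetilde\sigma$ defined in~\eqref{eq:tilde} has law $\mu^-$, and that
$\sigma_u-\widetilde\sigma_u=2\cdot\one_{\{u\in D\}}$.

Let $z_n$ be uniform on $\Lambda_n\setminus\{0\}$ and independent of $(\sigma,\rho,\eta)$,
and let $\mathcal E$ be any event determined by this triple. Applying~\eqref{eq:mixing}
with $g=\QQ(\mathcal E\mid\sigma)$, and the ergodic theorem to $\widetilde\sigma$, we
obtain
\begin{equation}\label{eq:density-D}
  \lim_n\QQ(\mathcal E,\ z_n\in D)=\tfrac12\,\QQ(\mathcal E)\bigl[(2a-1)m^*+m^*\bigr]
  =a\,m^*\,\QQ(\mathcal E).
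\end{equation}
Taking $\mathcal E$ to be the sure event shows that $D\ne\emptyset$ with positive
probability. Then $\sigma$ has an infinite plus cluster with positive probability, and
hence almost surely by tail triviality. This is the existence statement of the theorem.

Since $\widetilde\sigma\le\sigma$ with equality outside $D$, a plus cluster of $\sigma$
that avoids $D$ is also a plus cluster of $\widetilde\sigma$. If $\mu^-$ has no infinite
plus cluster, this already gives $\QQ(\mathcal A)=0$.

Otherwise, by ergodicity and~\ref{r:bk}, the configuration $\widetilde\sigma$ has almost
surely exactly one infinite plus cluster $\widetilde{\mathcal C}$. On $\mathcal A$, the
set $\widetilde{\mathcal C}$ is a plus cluster of $\sigma$ that avoids $D$. Suppose that
$\mathcal A$ occurs, that $z_n\in D$ and that $\widetilde{\mathcal C}$ meets
$z_n+\Lambda_r$. Then two distinct infinite plus clusters of $\sigma$ meet
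$z_n+\Lambda_r$, so $\tau_{z_n}\sigma\notin\mathsf U_{r,R}$ for every $R>r$.
By~\eqref{eq:density-D} and the translation invariance of $\mu^-$,
\[
  a\,m^*\,\QQ(\mathcal A)=\lim_n\QQ(\mathcal A,\ z_n\in D)
  \le\QQ\bigl(\widetilde{\mathcal C}\cap\Lambda_r=\emptyset\bigr)+\nu(\mathsf U_{r,R}^c).
\]
Let $R\to\infty$, using~\eqref{eq:local-uniqueness}, and then $r\to\infty$. Since
$am^*>0$, we conclude that $\QQ(\mathcal A)=0$. This completes the proof of
Theorem~\ref{thm:uniqueness}.\qed

\begin{rem}
  Under any Gibbs measure, an infinite cluster is almost surely one-ended. Indeed, suppose
  that with positive probability the removal of some box left two infinite pieces of a
  plus cluster. Setting the spins of that box to $-1$ would then produce two infinite plus
  clusters with positive probability, by finite energy.
\end{rem}

\begin{rem}
  Theorem~\ref{thm:uniqueness} concerns spin clusters, and Lemma~\ref{lem:key} relies on
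  the symmetry between the two phases. The argument does not address the corresponding
  question for random-cluster measures that are not translation invariant, which is
  discussed in~\cite[Chapter~4]{grimmett}.
\end{rem}

\end{document}
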